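\documentclass{amsart}
\usepackage{amssymb,amsthm}
\allowdisplaybreaks[4]

\newcommand{\R}{\mathbb{R}}
\newcommand{\SW}{\mathcal{W}}
\newcommand{\BW}{\mathbf{W}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Rcn}{\overline{\mathrm{Ric}}}
\newcommand{\secn}{\overline{\mathrm{sec}}}
\newcommand{\vn}[1]{\lVert#1\rVert}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\arcosh}{arcosh}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\begin{document}

\title[The sharp lifespan threshold for Willmore flow]{Willmore flow of surfaces in Riemannian spaces: The sharp concentration threshold and finite time singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how much curvature a closed surface in a Riemannian 3-manifold may concentrate without losing a lower bound on the lifespan of its Willmore flow. If $\int|A|^2d\mu\le\ve<8\pi$ on every intrinsic disc of radius $\rho$, then the flow exists for a time $\rho^4/c(\ve)$. The ambient space need only have sectional curvature bounded by $\rho^{-2}$ in modulus and injectivity radius at least $\rho$. No bound on area or on derivatives of the ambient curvature is assumed. The statement fails at $\ve=8\pi$. To show this we construct embedded spheres in $\R^3$, with Willmore energy arbitrarily close to $8\pi$, whose flow becomes singular in finite time.
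\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a closed orientable surface and $N$ a smooth complete Riemannian 3-manifold. An immersion $f:\Sigma\to N$ has Willmore energy
\[
\SW(f)=\frac14\int_\Sigma H^2\,d\mu\,.
\]
We write $\nu$ for a local unit normal, $A$ for the second fundamental form, $H$ for its trace and $A^o$ for its tracefree part. The Willmore flow is the equation
\begin{equation}\label{EQwf}
\partial_tf=-\BW\nu\,,\qquad \BW=\Delta H+H|A^o|^2+H\Rcn(\nu,\nu)\,,
\end{equation}
along which $\frac{d}{dt}\SW=-\frac12\int_\Sigma\BW^2d\mu$. We take the following standard fact as our starting point; see \cite{Link,MWW}.

\begin{thm}[Local existence]\label{TMste}
Each smooth immersion $f_0:\Sigma\to N$ is the initial value of a unique maximal smooth solution $f:\Sigma\times[0,T)\to N$ of \eqref{EQwf}.
\end{thm}

Kuwert and Sch\"atzle \cite{KS02} proved that in Euclidean space $T\ge\rho^4/c$, provided that $\int|A|^2d\mu$ is initially below a small constant in every ambient ball of radius $\rho$. Metzger, Wheeler and Wheeler \cite{MWW} gave two such theorems in 3-manifolds. One is for simply connected spaces of non-positive curvature, and the other assumes that the concentration of area is small as well. Link \cite{Link} proved a version in every codimension, in which the bound involves the total area and energy of $f_0$. All three Riemannian results require small concentration and bounds on five derivatives of the ambient curvature. More recent lifespan estimates concern complete surfaces \cite{Li} and surfaces with boundary \cite{BS} in Euclidean space, again under smallness assumptions.

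Our first result replaces the small constant by any number below $8\pi$ and removes the auxiliary hypotheses. We denote balls in $N$ by $B_\rho(x)$ and geodesic discs of the induced metric by $D_\rho(p)$. Since $D_\rho(p)\subset f^{-1}(B_\rho(f(p)))$, a bound on discs is a weaker assumption than the same bound on balls.

\begin{thm}[Lifespan theorem below $8\pi$]\label{TMlife}
For each $\ve\in(0,8\pi)$ there is a $c<\infty$, depending only on $\ve$, with the following property. Suppose that $\rho>0$ and
\begin{equation}\label{EQambient}
|\secn|\le\rho^{-2}\,,\qquad \operatorname{inj}(N)\ge\rho\,.
\end{equation}
Let $f:\Sigma\times[0,T)\to N$ be a maximal solution of \eqref{EQwf} with
\begin{equation}\label{EQhyp}
\int_{D_\rho(p)}|A|^2d\mu\Big|_{t=0}\le\ve\qquad\text{for all }p\in\Sigma\,.
\end{equation}
Then $T>\rho^4/c$. Moreover, for $t\le\rho^4/c$, $p\in\Sigma$ and $x\in N$,
\begin{align}
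\int_{D_{\rho/c}(p)}|A|^2d\mu&\le\frac{\ve+8\pi}2\,,\label{EQint}\\
\int_{f^{-1}(B_\rho(x))}\big(|A|^2+\rho^{-2}\big)d\mu&\le c\int_{f^{-1}(B_{2\rho}(x))}\big(|A|^2+\rho^{-2}\big)d\mu\Big|_{t=0}\,.\label{EQext}
\end{align}
\end{thm}

\begin{rmk}
The concentration estimates in \cite{MWW} are stated with the same ball on both sides. Some enlargement is necessary in \eqref{EQext}, because the surface may enter a ball that was initially empty.
\end{rmk}

The threshold in a lifespan theorem can be optimal only if some flow has $T<\infty$. Mayer and Simonett \cite{MS} found numerical evidence for such flows. Blatt \cite{Blatt} constructed immersed spheres whose flow is singular either in finite or in infinite time. We know of no earlier proof that the first alternative occurs for a closed surface in $\R^3$. Our second result shows that it does, and that Theorem \ref{TMlife} fails at $\ve=8\pi$.

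\begin{thm}[Finite time singularities]\label{TMsing}
For every $\tau>0$ there is a smoothly embedded sphere of revolution $f_0:\mathbb S^2\to\R^3$ with
\[
\SW(f_0)<8\pi+\tau\qquad\text{and}\qquad\sup_{x\in\R^3}\int_{f_0^{-1}(B_1(x))}|A|^2d\mu<8\pi
\]
whose Willmore flow has maximal existence time $T\le\tau$.
\end{thm}

Thus the estimate $T\ge\rho^4/c(\ve)$ holds \emph{if and only if} $\ve<8\pi$, whether concentration is measured on discs or on balls. The energy level in Theorem \ref{TMsing} is also optimal, since spheres in $\R^3$ with $\SW\le8\pi$ flow for all time \cite[Theorem 5.2]{KS04}.

\begin{rmk}
The constant $c(\ve)$ is not explicit, as Proposition \ref{PRpoint} is proved by compactness. We work in codimension one only. Sharpness is proved for $N=\R^3$, not for each ambient space separately.
\end{rmk}

Theorem \ref{TMlife} has a direct consequence for blowups. Suppose that \eqref{EQambient} holds for some $\rho$ and that $T<\infty$. Let $\rho(t)\to0$ with $\rho(t)^4/(T-t)\to\infty$ as $t\to T$. Restarting the flow at time $t$ shows that
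\[
\liminf_{t\to T}\ \sup_{p\in\Sigma}\int_{D_{\rho(t)}(p)}|A|^2d\mu\ge8\pi\,.
\]
So every finite time singularity concentrates at least the total curvature of a catenoid.

\section{Notation and setting.}

Quantities on $N$ carry a bar, and $A_{ij}=\langle\overline\nabla_j\partial_if,\nu\rangle$. The induced metric is $g$, its Gauss curvature is $K$ and its distance is $d$. We put $d_p=d(p,\cdot)$ and write $d_N$ for the distance in $N$. We call $N$ \emph{normalised} if \eqref{EQambient} holds with $\rho=1$. Enlarging the metric by a constant factor preserves this property. In a normalised space the Gauss equation $H^2-2K=|A|^2-2\,\secn(T\Sigma)$ gives
\begin{equation}\label{EQe}
|A|^2+1\le\ee\le|A|^2+5\,,\qquad\text{where }\ \ee:=H^2-2K+3\,.
\end{equation}
We work with $\ee$ because its evolution involves no derivative of the ambient curvature.

Each point of a normalised space is the origin of coordinates $y$, defined on a ball of universal radius, in which $\overline g_{ij}(0)=\delta_{ij}$ and $|\partial\overline g_{ij}|$ is universally bounded \cite{JK}. Let $g^e$ and $A^e$ be the fundamental forms of $f$ with respect to the Euclidean metric of this chart. Then
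\begin{equation}\label{EQchart}
g^e=g+O(|y|)\,,\qquad A^e=(1+O(|y|))A+O(\vn{\partial\overline g}_\infty)\,.
\end{equation}

We need the Fiala--Hartman inequality; see \cite{Hartman} and \cite[Chapter 4]{SST}. Suppose that $D_R(p)$ has compact closure in a smooth Riemannian surface. For almost every $r<R$ the boundary $\partial D_r(p)$ is piecewise smooth. If it is not empty, its length satisfies
\begin{equation}\label{EQfiala}
L(r)\le2\pi r-\int_0^r\int_{D_s(p)}K\,d\mu\,ds=2\pi r-\int(r-d_p)_+K\,d\mu\,.
\end{equation}
In particular $|D_r(p)|\le(\pi+\frac12\int_{D_r(p)}K^-d\mu)r^2$. If $\int_{D_r(p)}|A|^2d\mu\le8\pi$, the Gauss equation now gives
\begin{equation}\label{EQarea}
\begin{aligned}
&L(r)\le6\pi r\ \text{ and }\ |D_r(p)|\le3\pi r^2&&\text{in }\R^3,\\
&|D_r(p)|\le6\pi r^2&&\text{if $N$ is normalised and }r\le1.
\end{aligned}
\end{equation}

Finally, we use the following special case of \cite[Theorem 0.2]{Link} as a continuation criterion. Its constants do not enter our estimates.

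\begin{thm}[Link]\label{TMlink}
Let $N$ be closed and $\Lambda<\infty$. There are $\ve_1,c_1,s_1>0$ with the following property. If $f_0$ has area and energy at most $\Lambda$, if $s\le s_1$, and if $\int_{f_0^{-1}(\overline{B_s(x)})}|A|^2d\mu\le\ve_1$ for all $x\in N$, then $T\ge c_1s^4$.
\end{thm}

\section{Evolution equations and conservation laws.}

\begin{lem}\label{LMlocal}
Along \eqref{EQwf}, every smooth function $\varphi$ of space and time satisfies
\begin{multline*}
\frac d{dt}\int_\Sigma\ee\,\varphi\,d\mu+2\int_\Sigma\BW^2\varphi\,d\mu\\
=\int_\Sigma\ee\,\partial_t\varphi\,d\mu-\int_\Sigma\BW\big(4\langle\nabla H,\nabla\varphi\rangle+2\langle A,\nabla^2\varphi\rangle-3H\varphi\big)d\mu\,.
\end{multline*}
\end{lem}

\begin{proof}
For a normal speed $u$ we have $\partial_tg=-2uA$, $\partial_td\mu=-uH\,d\mu$, and
\[
\partial_tH=\Delta u+\big(|A|^2+\Rcn(\nu,\nu)\big)u\,,\qquad\partial_t(K\,d\mu)=\nabla^i\nabla^j\big(u(Hg_{ij}-A_{ij})\big)d\mu\,.
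\]
Integration by parts turns $\int\varphi\,\partial_t(\ee\,d\mu)$ into
\[
\int_\Sigma u\Big(2\Delta(H\varphi)+2\big(|A^o|^2+\Rcn(\nu,\nu)\big)H\varphi-2\langle Hg-A,\nabla^2\varphi\rangle-3H\varphi\Big)d\mu\,.
\]
The terms in $H\Delta\varphi$ cancel. Now set $u=-\BW$.
\end{proof}

For Theorem \ref{TMsing} we consider immersions $\mathbb S^2\to\R^3$ that are equivariant under $O(2)$, acting about the $z$-axis, and under $z\mapsto-z$. By uniqueness the flow preserves these symmetries. Parametrise the profile curve from equator to pole by arclength, as $(r,z):[0,\ell]\to\R^2$ with $r'=\cos\theta$ and $z'=\sin\theta$. Then $r>0$ on $[0,\ell)$, and
\[
r(0)=:\lambda\,,\quad z(0)=0\,,\quad\theta(0)=\tfrac\pi2\,,\quad H'(0)=0\,,\quad r(\ell)=0\,,\quad\cos\theta(\ell)=-1\,.
\]
With $\nu=(-\sin\theta,\cos\theta)$ the principal curvatures are $k_1=\theta'$ and $k_2=r^{-1}\sin\theta$. We set $Q=k_1-k_2$, so that $\BW=r^{-1}(rH')'+\frac12HQ^2$. With $dm=r\,ds$ we define
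\[
E=\int_0^\ell H^2dm-8=\frac{\SW-8\pi}\pi\,,\qquad\mathcal A=\int_0^\ell dm\,,\qquad\delta=\Big(\int_0^\ell\BW^2dm\Big)^{1/2}.
\]
Along the flow,
\begin{equation}\label{EQEdot}
\frac{dE}{dt}=-2\delta^2\,,\qquad\frac{d\mathcal A}{dt}=\int_0^\ell H\BW\,dm\,.
\end{equation}
We also define real functions $F$ and $P$ by
\begin{equation}\label{EQFP}
F+iP/r=re^{i\theta}\big(H'-\tfrac i2HQ\big)\,.
\end{equation}
They encode the conservation laws that come from translations and dilations; compare \cite{Bernard,Riviere}.

\begin{lem}
On the profile curve we have
\begin{gather}
(re^{i\theta})'=1+iHre^{i\theta}\,,\label{EQw}\\
\int_0^sH^2dm+\int_s^\ell Q^2dm=E+4\big(1-\cos\theta(s)\big)\,,\label{EQbog}\\
F'=r\BW\cos\theta\,,\qquad P'=(r^2\BW+F)\sin\theta\,,\qquad P(0)=0\,.\label{EQcons}
\end{gather}
\end{lem}

\begin{proof}
Both sides of \eqref{EQw} equal $e^{i\theta}(\cos\theta+irk_1)$. Identity \eqref{EQbog} follows by integrating $r(H^2-Q^2)=-4(\cos\theta)'$ over $[s,\ell]$. Next, $k_2'=Q\cos\theta/r$, so $Q'=H'-2Q\cos\theta/r$. Differentiating \eqref{EQFP} therefore gives
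\[
(F+iP/r)'=re^{i\theta}\Big(\BW+\tfrac12HQ\,\frac{\sin\theta+i\cos\theta}r\Big)=re^{i\theta}\BW+\tfrac i2HQ\,.
\]
Together with $\frac12rHQ=F\sin\theta-(P/r)\cos\theta$ this yields \eqref{EQcons}.
\end{proof}

\section{Estimates with concentration of curvature below $8\pi$.}

In this section $\ve<8\pi$, and $c$ denotes constants depending only on $\ve$. We first treat a single immersion. The next lemma is a simple form of an idea of M\"uller and \v Sver\'ak \cite{MuS}.

\begin{lem}\label{LMgauss}
Let $M$ be an oriented surface immersed in $\R^3$. Let $\chi$ be a Lipschitz function with compact support and $\int_{\operatorname{spt}\chi}|A|^2d\mu\le\ve$. Then
\[
\Big|\int_M\chi K\,d\mu\Big|\le c\int_M|\nabla\chi|\,|A|\,d\mu\,.
\]
\end{lem}

\begin{proof}
Since $|K|\le\frac12|A|^2$, the compact set $\nu(\operatorname{spt}\chi)\subset\mathbb S^2$ has area at most $\ve/2<4\pi$. Choose a smooth $\psi$ supported in its complement, with $0\le\psi\le c$ and integral $4\pi$. A solution of $\Delta h=1-\psi$ on $\mathbb S^2$ has $|dh|\le c$. The form $\omega=\nu^*(*dh)$ satisfies $|\omega|\le c|A|$, and $d\omega=K\,d\mu$ on $\operatorname{spt}\chi$. Now apply Stokes' theorem.
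\end{proof}

We next compare intrinsic and extrinsic distance. Geodesic discs of small total curvature were studied by Sun and Zhou \cite{SZ}. Our argument is a version, for the intrinsic distance, of Simon's proof \cite{Simon} of the Li--Yau inequality.

\begin{prop}[Comparison of distances]\label{PRchord}
There is an $\alpha=\alpha(\ve)\in(0,1)$ with the following property. If $N$ is normalised, $\sigma\le1$ and $\int_{D_\sigma(p)}|A|^2d\mu\le\ve$, then
\begin{align}
d_N(f(p),f(q))&\ge\alpha\,d(p,q)&&\text{whenever }d(p,q)\le\alpha\sigma\,,\label{EQchord}\\
\int_{D_s(p)}\big(|A|^2+1\big)d\mu&\ge\alpha s^2&&\text{whenever }s\le\alpha\sigma\,.\label{EQlower}
\end{align}
\end{prop}

\begin{proof}
By scaling it suffices to treat $\sigma=1$. By \eqref{EQchart} and \eqref{EQarea}, the integral of $|A^e|^2$ with respect to $g^e$ is at most $(\ve+8\pi)/2$ on a disc $D_{1/c}(p)$. On this disc the two sets of distances are comparable, and $|A^e|^2+1\le c(|A|^2+1)$. After another scaling and a change of $\ve$, we may therefore assume that $N=\R^3$, that $D_1(p)$ has compact closure, and that $\int_{D_1(p)}|A|^2d\mu\le\ve$.

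Let $X=f-x$ for some $x\in\R^3$, and let $\zeta\ge|X|$ be positive and 1-Lipschitz. Then $2\langle X,\nabla\zeta\rangle/\zeta\le1+|X^\top|^2/\zeta^2\le2-|X^\perp|^2/\zeta^2$. Hence
\begin{equation}\label{EQdiv}
\dv\frac{X^\top}{\zeta^2}=\frac{2+H\langle X,\nu\rangle}{\zeta^2}-\frac{2\langle X,\nabla\zeta\rangle}{\zeta^3}\ge\frac{|X^\perp|^2}{\zeta^4}-\frac{|H|\,|X^\perp|}{\zeta^2}\ge-\frac{H^2}4\,.
\end{equation}
Take $q\in D_{1/2}(p)$, $x=f(q)$ and $\zeta=d_q$. The flux through small circles about $q$ tends to $2\pi$. So for almost every $s<\frac12$, with $n$ the outer conormal,
\begin{equation}\label{EQflux}
\frac1{s^2}\int_{\partial D_s(q)}\langle f-f(q),n\rangle\ge2\pi-\frac14\int_{D_s(q)}H^2d\mu\,.
\end{equation}
For $q=p$ the left side is at most $L(s)/s$. Thus $\int_{D_s(p)}H^2d\mu\ge4\pi$ or $|D_s(p)|\ge\pi s^2/2$, which proves \eqref{EQlower}.

To prove \eqref{EQchord}, fix $\eta\in(0,\frac18)$. Discs without a named centre are centred at $p$. The annuli $D_{2R}\setminus D_{2\eta R}$ with $R=\eta^j/4$ and $0\le j\le\eta^{-2}$ are disjoint. One of them has $\int|A|^2d\mu\le8\pi\eta^2$. For this $R$, the Cauchy--Schwarz inequality and \eqref{EQarea} give $\int_{D_{2R}}|A|\,d\mu\le c\eta R$. Lemma \ref{LMgauss} and \eqref{EQfiala} then show that
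\begin{equation}\label{EQgood1}
L(r)\le2\pi r+c\eta R\qquad\text{for almost every }r\in(R/2,R)\,.
\end{equation}
Applying Lemma \ref{LMgauss} with $\chi=\min\{1,(2-d_p/R)_+\}$ we also find
\begin{equation}\label{EQgood2}
\int_{D_R}H^2d\mu\le\int\chi\big(|A|^2+2K\big)d\mu\le\ve+c\eta\,.
\end{equation}

Suppose that $q$ satisfies $0<b:=d(p,q)\le\eta R$ and $a:=|f(p)-f(q)|\le\eta b$. Choose generic radii $s\in(b/4,b/2)$ and $r\in(R/2,R)$. We integrate \eqref{EQdiv} over $D_r\setminus(D_s(p)\cup D_s(q))$, with $x=f(p)$ and $\zeta=a+\min\{d_p,d_q\}$. On the two inner boundaries $\zeta=a+s$. By \eqref{EQarea}, the fluxes there differ from those in \eqref{EQflux} by at most $ca/s\le c\eta$. On the outer boundary $|X|/\zeta^2\le1/(r-b)$. Using \eqref{EQgood1} and \eqref{EQgood2}, we obtain
\[
4\pi\le\frac{L(r)}{r-b}+\frac14\int_{D_r}H^2d\mu+c\eta\le2\pi+\frac\ve4+c\eta\,.
\]
This is false for $\eta=\eta(\ve)$ small. Since $R$ is bounded below in terms of $\eta$, \eqref{EQchord} follows.
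\end{proof}

The following gap lemma is assembled from known results.

\begin{lem}\label{LMgap}
A complete connected oriented Willmore surface $f:M\to\R^3$ with $\int_M|A|^2d\mu<8\pi$ is a plane.
\end{lem}

\begin{proof}
Closed surfaces have $\int|K|\,d\mu\ge4\pi$, so $M$ is not compact. Take $\chi=\min\{1,(2-d_p/R)_+\}$ in Lemma \ref{LMgauss} and let $R\to\infty$. By \eqref{EQarea} we get $\int K\,d\mu=0$, and so $4\SW(f)=\int|A|^2d\mu<8\pi$.

By \cite[Corollary 4.3.2]{MuS}, a complete noncompact surface in $\R^3$ with $\int|A|^2d\mu<8\pi$ is properly embedded and conformal to the plane. Its end has multiplicity $m=1$, because $\int K\,d\mu=2\pi(1-m)$. Inversion about a point off the surface gives a branched Willmore sphere with one singular point, of multiplicity one, and with energy $\SW(f)+4\pi$; see \cite[Section 2]{LN}. By \cite[Theorem 1.1]{LN}, which builds on \cite{Bryant,KS04}, a branched Willmore sphere with at most three singular points, counted with multiplicity, has energy in $4\pi\mathbb N$. Hence $\SW(f)=0$, and so $A=0$.
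\end{proof}

For small $\ve$ and Euclidean balls, the next estimate goes back to \cite{KS01}.

\begin{prop}[Pointwise estimate]\label{PRpoint}
If $N$ is normalised, $s\le1$ and $\int_{D_s(p)}|A|^2d\mu\le\ve$, then
\[
|A|^2(p)\le c\big(\vn{\BW}_{L^2(D_s(p))}+s^{-2}\big)\,.
\]
\end{prop}

\begin{proof}
We may scale to $s=1$. Suppose that immersions $f_k$ into normalised spaces $N_k$ violate the estimate at $p_k$ with $c=k$. Let $q_k$ maximise $(1-d_{p_k})|A|$ on $D_1(p_k)$, and rescale so that $|A|(q_k)=1$. There are then radii $R_k\to\infty$ such that on $D_{R_k}(q_k)$
\[
|A|\le2\,,\qquad\vn A_{L^2}^2\le\ve\,,\qquad\vn{\BW}_{L^2}\le1/k\,.
\]
The rescaled ambient curvatures tend to zero. In the rescaled charts about $f_k(q_k)$, the ambient metrics converge to the Euclidean metric in $C^1_{\rm loc}(\R^3)$.

By \eqref{EQchart}, near any point at bounded distance from $q_k$ the surface is a graph over a disc of fixed size, with bounded $C^2$ norm. In graph coordinates $g$ is uniformly Lipschitz and $\Delta H$ is bounded in $L^2$. So $H$ is locally bounded in $W^{2,2}$, and hence in $W^{1,4}$. Let $e_1,e_2$ be the Gram--Schmidt frame of these coordinates. The Codazzi equations give
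\[
\big|(e_1+ie_2)(A^o_{11}-iA^o_{12})\big|\le c(1+|\nabla H|)\,.
\]
The operator $e_1+ie_2$ is elliptic with uniformly Lipschitz coefficients. Thus $A$ is locally bounded in $W^{1,4}\subset C^{1/2}$. Along a subsequence $A$ converges locally uniformly, and by \eqref{EQchart} the graphs converge in $C^2$.

Patching the limit graphs together as in \cite{Langer}, we obtain a complete connected oriented pointed surface in $\R^3$ of class $C^{2,1/2}$. It has $\int|A|^2d\mu\le\ve$, and $|A|=1$ at the base point. It solves $\BW=0$ with $H\in W^{2,2}_{\rm loc}$, so it is smooth by Schauder theory. This contradicts Lemma \ref{LMgap}.
\end{proof}

We now return to the flow, in a normalised space. An ambient ball may contain arbitrarily many layers of the surface, so we follow them one at a time. Put $\ve'=(\ve+8\pi)/2$ and $\alpha=\alpha(\ve')$. Fix $\sigma,a,b>0$, depending only on $\ve$, such that
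\begin{equation}\label{EQparam}
\frac{7\sigma}\alpha\le1\,,\qquad30\pi\Big(\frac{7\sigma}\alpha\Big)^2\le\frac{\ve'-\ve}2\,,\qquad b=\frac{\alpha\sigma}4\,,\qquad a=\frac{\alpha b}6\,.
\end{equation}
For the rest of this section we assume that $t_1<T$ and
\begin{equation}\label{EQboot}
\int_{D_\sigma(p)}|A|^2d\mu\le\ve'\qquad\text{for all }p\in\Sigma\,,\ t\in[0,t_1]\,.
\end{equation}
At these times \eqref{EQchord} gives the dichotomy
\begin{equation}\label{EQdich}
d_N(f(p),f(q))\le6a\quad\Longrightarrow\quad d(p,q)\le b\ \text{ or }\ d(p,q)>4b\,.
\end{equation}

Hence $d(p,q)\le b$ is an equivalence relation on $f^{-1}(B_a(x))$. We call its classes \emph{sheets over $x$}. Let $S$ and $S'$ be sheets over points at distance at most $4a$. We call them \emph{close} if $d(p,p')\le b$ for some $p\in S$ and $p'\in S'$. By \eqref{EQdich} this inequality then holds for all such pairs. Sheets over the same point are close exactly when they are equal.

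A \emph{moving sheet} is a family $S(t)$ of sheets over a fixed point $x$, defined on a time interval, such that near each time all $S(t)$ contain a common point of $\Sigma$. Since $d(p,p')$ is continuous in $t$, \eqref{EQdich} shows that
\begin{equation}\label{EQclose}
\text{two moving sheets that are close at one time are close at all times.}
\end{equation}
Let $\tilde\gamma\in C_c^\infty(B_a(x))$ satisfy $0\le\tilde\gamma\le1$ and $\vn{\tilde\gamma}_{C^2}\le c$. Set $\gamma=\tilde\gamma\circ f$ on $S(t)$ and $\gamma=0$ elsewhere. Distinct sheets are at least $4b$ apart, so $\gamma$ is smooth in space and time. It satisfies
\begin{equation}\label{EQgamma}
|\nabla\gamma|\le c\,,\qquad|\nabla^2\gamma|\le c(1+|A|)\,,\qquad|\partial_t\gamma|\le c|\BW|\,.
\end{equation}

\begin{lem}\label{LMsheet}
On every moving sheet, $\frac d{dt}\int_\Sigma\ee\,\gamma^4d\mu\le c$.
\end{lem}

\begin{proof}
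Let $Y=(\int\BW^2\gamma^4d\mu)^{1/2}$. The sheet lies in a disc of radius $\sigma$, so $\int_S\ee\,d\mu\le c$ by \eqref{EQarea}. If $\gamma(q)>0$, then $\gamma\ge\gamma(q)/2$ on the disc about $q$ of radius $\gamma(q)/c\le\sigma$. Proposition \ref{PRpoint} on this disc gives $\gamma^2|A|^2\le c(1+Y)$ at $q$. Hence $\int|A|^4\gamma^2d\mu\le c(1+Y)$. Integrating by parts and using the definition of $\BW$, we find
\[
\int_\Sigma|\nabla H|^2\gamma^2d\mu\le c\int_\Sigma\big(|H|\,|\BW|+|A|^4\big)\gamma^2d\mu+c\int_S|A|^2d\mu\le c(1+Y)\,.
\]
Lemma \ref{LMlocal} and \eqref{EQgamma} now yield
\begin{align*}
\frac d{dt}\int_\Sigma\ee\,\gamma^4d\mu+2Y^2&\le c\int_S|\BW|\gamma^2\big(\gamma|\nabla H|+\gamma|A|^2+|A|+1\big)d\mu\\
&\le cY(1+Y)^{1/2}\le Y^2+c\,.\qedhere
\end{align*}
\end{proof}

\begin{lem}\label{LMtrack}
Suppose that $t_1\le1/c$. Consider a sheet over $x$ at time $t_1$ that contains a point $q$ with $f(q,t_1)\in B_{a/4}(x)$. It extends uniquely to a moving sheet on $[0,t_1]$, and $\int_{S(0)}\ee\,d\mu|_{t=0}\ge1/c$.
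\end{lem}

\begin{proof}
The sheets through $q$ give an extension near $t_1$, and uniqueness follows from \eqref{EQclose}. Choose $\tilde\gamma$ equal to one on $B_{a/2}(x)$ and supported in $B_{3a/4}(x)$. At time $t_1$ we have $\gamma=1$ on $D_{a/4}(q)$, so $\int\ee\,\gamma^4d\mu\ge\alpha a^2/16$ by \eqref{EQlower}. By Lemma \ref{LMsheet}, this integral is at least $\alpha a^2/32$ at every earlier time to which the sheet extends.

Suppose that the sheet is defined on $(t_*,t_1]$ with $t_*\ge0$. Choose $t_k\downarrow t_*$ and $q_k\in S(t_k)$ with $\gamma(q_k,t_k)>0$ and $q_k\to q_*$. Then $f(q_*,t_*)\in B_a(x)$. The sheets through $q_*$ form a moving sheet near $t_*$, which contains $q_k$ at time $t_k$ for large $k$. By \eqref{EQclose} it continues $S$. So the extension reaches $t=0$.
\end{proof}

A covering argument would now lose a constant factor, which we cannot afford. We use a partition of unity instead.

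\begin{prop}[Control on the concentration of curvature]\label{PRcontrol}
There is a $t_0=t_0(\ve)>0$ with the following property. Assume \eqref{EQhyp} with $\rho=1$, and \eqref{EQboot} with $t_1\le t_0$. Then at time $t_1$ the estimate \eqref{EQext} holds, and
\[
\int_\Sigma\ee\,d\mu\le c\int_\Sigma\ee\,d\mu\Big|_{t=0}\,,\qquad\sup_{p\in\Sigma}\int_{D_\sigma(p)}|A|^2d\mu<\ve'\,.
\]
\end{prop}

\begin{proof}
Let $\{x_j\}$ be a maximal $a/16$-separated subset of $N$. By volume comparison the balls $B_a(x_j)$ have overlap at most $c$. By Hessian comparison there are cutoff functions $\tilde\gamma_j$ supported in $B_{a/4}(x_j)$, with $\vn{\tilde\gamma_j}_{C^2}\le c$ and $\sum_j\tilde\gamma_j^4=1$.

Let $U\subset\Sigma$ be open. Let $\mathcal S$ be the set of pairs $(j,S)$, where $S$ is a sheet over $x_j$ at time $t_1$ containing a point of $U$ at which $\tilde\gamma_j\circ f>0$. Extend these sheets by Lemma \ref{LMtrack}, and let $U_0$ be the union of the sets $S(0)$. For fixed $j$ these sets are disjoint, by \eqref{EQclose}. So Lemma \ref{LMtrack} gives $\#\mathcal S\le c\int_{U_0}\ee\,d\mu|_{t=0}$. Summing Lemma \ref{LMsheet} over $\mathcal S$, we obtain
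\begin{equation}\label{EQsum}
\int_U\ee\,d\mu\Big|_{t=t_1}\le\int_{U_0}\ee\,d\mu\Big|_{t=0}+ct_1\#\mathcal S\le(1+ct_1)\int_{U_0}\ee\,d\mu\Big|_{t=0}\,.
\end{equation}
Taking for $U$ the preimage of $B_1(x)$ at time $t_1$ proves \eqref{EQext}. Taking $U=\Sigma$ proves the global bound.

Now let $U=D_\sigma(p)$ at time $t_1$. For $q\in U$ let $S_q$ be the moving sheet over $f(q,t_1)$ that contains $q$ at time $t_1$. Each sheet in $\mathcal S$ is close to some $S_q$. Subdividing a geodesic from $q$ to $p$, we join $S_q$ to $S_p$ in at most $\sigma/a+1$ steps, with consecutive sheets close. By \eqref{EQclose} all these relations hold at time zero as well. At that time every point of $U_0$ is therefore within distance $(\sigma/a+2)b<7\sigma/\alpha$ of a fixed point of $S_p(0)$. By \eqref{EQhyp}, \eqref{EQe}, \eqref{EQarea} and \eqref{EQparam},
\[
\int_{U_0}\ee\,d\mu\Big|_{t=0}\le\ve+\frac{\ve'-\ve}2\,.
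\]
The last claim now follows from \eqref{EQsum} if $t_0$ is small.
\end{proof}

\section{Estimates near a small neck.}

The initial surfaces for Theorem \ref{TMsing} consist of two very large spheres, joined by a small catenoid and perturbed by a bump of height $\kappa$. We shall show that the neck exerts almost no force on the two layers. Their height therefore follows the linear equation $\partial_tu=-\Delta^2u$. This equation has no maximum principle, and we choose the bump so that it drives the layers through each other on the axis. The neck cannot survive this. A similar matching of a bubble to a linear outer solution appears in the formal asymptotics for harmonic map flow \cite{BHK}.

Fix $\tau>0$. We identify radial functions on $\R^2$ with functions of $r$, and in this section $\Delta$ is the Laplacian of $\R^2$. The first lemma expresses the well-known change of sign of the biharmonic heat kernel.

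\begin{lem}\label{LMv}
There is a radial $v\in C_c^\infty(\{r>3\})$ with $v\ge0$ and $(e^{-\tau\Delta^2}v)(0)<0$.
\end{lem}

\begin{proof}
The kernel $\Gamma$ with Fourier transform $e^{-\tau|\xi|^4}$ is a nonzero radial Schwartz function, and it is real analytic. The Taylor series of $e^{-\tau|\xi|^4}$ has no terms of degree $4j+2$, so $\int|x|^{4j+2}\Gamma\,dx=0$ for all $j$. If $\Gamma\ge0$ on $\{r>3\}$, then $\Gamma>0$ somewhere in $\{r>4\}$, and these moments are positive for large $j$. Hence $\Gamma<0$ on some annulus in $\{r>3\}$. Take a nonzero $v\ge0$ supported there.
\end{proof}

Choose $r_*\ge4$ with $v=0$ for $r\ge r_*$. Choose a smooth $\chi$ with values in $[0,1]$, equal to one for $r\le3$ and to zero for $r\ge4$. For small $\kappa>0$ put $R=\exp(\kappa^{-3})$. The initial profile is the graph
\begin{equation}\label{EQinit}
z=\chi(r)\kappa^2\arcosh\frac r{\kappa^2}+\kappa v(r)+(1-\chi(r))\big(R-\sqrt{R^2-r^2}\,\big)
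\end{equation}
over $\kappa^2\le r\le r_*$, continued to the pole $(0,2R)$ along the circle of radius $R$ about $(0,R)$. Since $z>0$ away from the equator, rotation and reflection give a smoothly embedded sphere $f_0^\kappa$.

Constants may now depend on $\tau$, $v$ and $\chi$, but not on $\kappa$ or $t$. On the graph \eqref{EQinit} we have $H=0$ for $r\le3$ and $|H|\le c\kappa$ elsewhere. On the rest of the profile $Q=0$. So \eqref{EQbog} gives
\begin{equation}\label{EQE0}
E|_{t=0}\le c\kappa^2\le1\,.
\end{equation}
\emph{In the remainder of this section we assume that $\kappa$ is small and that the flow from $f_0^\kappa$ exists on $[0,\tau]$.} For radial $\phi\in C_c^\infty(\R^2)$ we define
\[
I_\phi(t)=\int_0^{1/\kappa}\phi(r)\,z\cos\theta\,dm\,.
\]

\begin{prop}[Control on the neck]\label{PRneck}
We have $\int_0^\tau\delta^2dt\le c\kappa^2$. For all $t\le\tau$ we have $\ell>1/\kappa$ and
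\begin{equation}\label{EQneck1}
\int_0^{1/\kappa}H^2dm\le c\kappa^2\,,\qquad\lambda\le\frac{c\kappa}{\log(1/\kappa)}\,.
\end{equation}
For $s\le1/\kappa$, with $\varrho=\sqrt{s^2+\lambda^2}$,
\begin{equation}\label{EQneck2}
|r-\varrho|\le c\kappa\varrho\,,\qquad\Big|e^{i\theta}-\frac{s+i\lambda}\varrho\Big|\le c\kappa\,,\qquad\Big|z-\lambda\arsinh\frac s\lambda\Big|\le c\kappa s\,.
\end{equation}
If $\phi$ is supported in $\{r<1/(2\kappa)\}$, then
\begin{equation}\label{EQIdot}
\frac d{dt}I_\phi=-\int_0^{1/\kappa}\phi(r)\,\BW\,dm\,.
\end{equation}
\end{prop}

\begin{proof}
By \eqref{EQEdot} and \eqref{EQE0} we have $\int_0^\tau\delta^2dt\le5$ and $|d\mathcal A/dt|\le3\delta$. Initially $\mathcal A\ge R^2$, so $\mathcal A\ge R^2/4$ on $[0,\tau]$. The real part of \eqref{EQw} gives $\ell=\int_0^\ell H\sin\theta\,dm\le3\sqrt{\mathcal A}$. Hence $\max r\ge\mathcal A/\ell\ge R/6$. From \eqref{EQbog} at $s=0$ we also get
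\[
\int_0^\ell k_2^2\,dm\le\frac12\int_0^\ell(H^2+Q^2)\,dm=6+E\le7\,.
\]

Let $[0,t_1]\subset[0,\tau]$ be the maximal interval on which $\lambda\le1$, and let $t\le t_1$. Then $r\le1+s$, so $\ell>1/\kappa$. We claim that $1-\cos\theta(s)\le\kappa^2$ for some $s\ge1/\kappa$. If not, then $\cos\theta\le\kappa^{-2}\sin^2\theta$ for all $s\ge1/\kappa$. This says that $(\log r)'\le\kappa^{-2}k_2^2\,r$ there. It follows that
\[
\max r\le(1+1/\kappa)\exp(7\kappa^{-2})<R/6\,,
\]
a contradiction.

At such an $s$, identity \eqref{EQbog} gives the first estimate in \eqref{EQneck1}. It also gives $E\ge-4\kappa^2$, so $\int_0^{t_1}\delta^2dt\le c\kappa^2$ by \eqref{EQEdot}. Since $r\le\lambda+s$, integration of \eqref{EQw} yields
\[
|re^{i\theta}-(s+i\lambda)|\le\int_0^s|H|\,dm\le c\kappa\varrho\qquad\text{for }s\le1/\kappa\,.
\]
This proves the first two estimates in \eqref{EQneck2}. The third follows by integrating $z'=\sin\theta$.

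The quantity $I_\phi$ is the integral of the form $\phi(r)zr\,dr$ along the arc $s\le1/\kappa$. This form vanishes at both ends of the arc, and its exterior derivative is $\phi(r)r\,dz\wedge dr$. The arc has normal velocity $-\BW\nu$, so \eqref{EQIdot} follows.

Fix a nonzero $\phi\ge0$ supported in $\{2<r<3\}$. By \eqref{EQinit} and \eqref{EQIdot} we have $|I_\phi|\le c\kappa$ on $[0,t_1]$. On the part of the arc where $2<r<3$, \eqref{EQneck2} shows that $1\le s\le4$, that $\cos\theta>0$, and that $z\ge\lambda\arsinh(1/\lambda)-c\kappa$. Therefore $\lambda\arsinh(1/\lambda)\le c\kappa$. This proves the second estimate in \eqref{EQneck1}. In particular $\lambda<1$ at time $t_1$, so $t_1=\tau$.
\end{proof}

The number $F(0)$ is the vertical force transmitted by the neck. The next lemma shows that it is small because of a logarithmic factor.

\begin{lem}\label{LMforce}
Fix $s_0\ge2$ and allow $c$ to depend on it. For $\kappa$ small, $t\le\tau$ and $s\le s_0$,
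\[
|F(0)|\le\frac{c(\kappa+\delta)}{\log(1/\kappa)}\,,\qquad|H(0)|+\frac{|P(s)|}{r(s)}\le c(\kappa+\delta)\,.
\]
\end{lem}

\begin{proof}
Put $\beta=\delta+|F(0)|$. On $[0,s_0]$ the radius $r$ is comparable to $s+\lambda$. So \eqref{EQcons} and \eqref{EQFP} give, in turn,
\begin{equation}\label{EQbeta}
|F-F(0)|\le c\delta r\,,\qquad|P|\le c\beta r\,,\qquad r|H'|+r|HQ|\le c\beta\,.
\end{equation}
By \eqref{EQneck1} there are $s_1\in[0,\lambda]$ and $s_2\in[1,2]$ with $|H(s_1)|\le c\kappa/\lambda$ and $|H(s_2)|\le c\kappa$. At $s_1$ we have $\sin\theta\ge\frac23$, and so $r|Q|=|rH-2\sin\theta|\ge1$. Now \eqref{EQbeta} gives $|H(s_1)|\le c\beta$, and then $|H(0)|\le c\beta$.

By \eqref{EQFP},
\begin{equation}\label{EQHprime}
rH'=F\cos\theta+(P/r)\sin\theta\,.
\end{equation}
Divide by $r$ and integrate from $s_1$ to $s_2$. Since $|\sin\theta|\le\lambda/\varrho+c\kappa$, we find
\[
|F(0)|\log\frac{r(s_2)}{r(s_1)}\le c\kappa+c\beta+c\beta\int_0^2\frac{|\sin\theta|}r\,ds\le c\kappa+c\beta\Big(1+\kappa\log\frac1\lambda\Big)\,.
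\]
The logarithm on the left is at least $\frac12\log(1/\lambda)$, and $\lambda\le\kappa$. Thus $|F(0)|\le c(\kappa+\beta)/\log(1/\kappa)$. Absorbing $|F(0)|$ on the left proves the first claim. It follows that $\beta\le c(\kappa+\delta)$, which proves the second.
\end{proof}

\begin{prop}[Linearisation]\label{PRlinear}
For each radial $\phi\in C_c^\infty(\R^2)$ there is a $c_\phi$ such that, for $\kappa$ small and $t\le\tau$,
\[
\Big|\frac d{dt}I_\phi+I_{\Delta^2\phi}\Big|\le\frac{c_\phi(\kappa+\delta)}{\log(1/\kappa)}\,.
\]
\end{prop}

\begin{proof}
We write $\simeq$ for equality up to an error of the stated size. All integrals may be taken over a fixed interval $[0,s_0]$, at whose right end $\phi(r)$ vanishes identically. On this interval \eqref{EQneck1} and \eqref{EQneck2} give
\begin{equation}\label{EQtilt}
r|e^{i\theta}-1|\le c\kappa\,.
\end{equation}
Let $\psi=\Delta\phi$, and note that $|\phi_r|+|\psi_r|\le cr$.

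By \eqref{EQtilt} we have $\vn{1-\cos\theta}_{L^2(dm)}\le c\sqrt\kappa$. Using \eqref{EQcons}, \eqref{EQHprime} and Lemma \ref{LMforce}, we compute
\begin{align*}
\int\phi\,\BW\,dm\simeq\int\phi F'ds&=-\phi(\lambda)F(0)-\int r\phi_rH'ds+\int\phi_r\frac Pr\sin\theta\,ds\\
&\simeq-\int r\phi_rH'ds=\lambda\phi_r(\lambda)H(0)+\int\psi Hr\cos\theta\,ds\,.
\end{align*}
The last boundary term is at most $c\lambda^2(\kappa+\delta)$. The imaginary part of \eqref{EQw} is $(r\sin\theta)'=Hr\cos\theta$. Hence, by \eqref{EQneck1} and \eqref{EQtilt},
\[
\int\psi Hr\cos\theta\,ds=-\lambda\psi(\lambda)-\int r\psi_r\sin\theta\cos\theta\,ds\simeq-\int r\psi_r\,z'\,ds=I_{\Delta\psi}\,.
\]
In the last step we integrated by parts and used $z(0)=0$. The claim now follows from \eqref{EQIdot}.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{TMlife}]
By parabolic scaling we may assume that $\rho=1$. Geodesic circles have measure zero, so $\sup_p\int_{D_\sigma(p)}|A|^2d\mu$ is continuous in $t$. It is at most $\ve$ initially. By Proposition \ref{PRcontrol} it cannot reach $\ve'$ at any time $t\le t_0$ with $t<T$. So \eqref{EQboot} and the conclusions of Proposition \ref{PRcontrol} hold at all these times. This gives \eqref{EQint} and \eqref{EQext}, once we know that $T>t_0$.

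Suppose that $T\le t_0$. Proposition \ref{PRpoint} and the energy identity imply that
\begin{equation}\label{EQL4}
\int_0^T\vn A_\infty^4\,dt\le c\int_0^T\Big(1+\int_\Sigma\BW^2d\mu\Big)dt<\infty\,.
\end{equation}
In the rest of the proof, $C$ may depend on $f_0$ and $N$. By Proposition \ref{PRcontrol} we have $\int_\Sigma\ee\,d\mu\le C$. By \eqref{EQext} the flow stays in a compact subset of $N$. A neighbourhood of this set embeds isometrically in a closed 3-manifold, obtained by doubling a larger smooth domain. So Theorem \ref{TMlink} applies at every $t<T$, with constants independent of $t$.

By \eqref{EQlower} and the bound on $\int_\Sigma\ee\,d\mu$, at each time $\Sigma$ is covered by at most $C$ discs of radius $\alpha\sigma/2$. By \eqref{EQchord}, each of these meets $f^{-1}(\overline{B_s(x)})$ in a set of diameter at most $2s/\alpha$. For small $s$, \eqref{EQarea} therefore gives
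\[
\int_{f^{-1}(\overline{B_s(x)})}|A|^2d\mu\le Cs^2\vn A_\infty^2\,.
\]
For $t$ near $T$ define $s$ by $c_1s^4=2(T-t)$. By Theorem \ref{TMlink} the left side exceeds $\ve_1$ for some $x$. Hence $\vn A_\infty^4\ge1/(C(T-t))$, which contradicts \eqref{EQL4}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TMsing}]
We show that $f_0^\kappa$ has the required properties for all small $\kappa$. The energy bound follows from \eqref{EQE0}.

A unit ball lies either in $\{r>1\}$ or in $\{r<3\}$. In the first region $|A|\le c\kappa$, and the area in a unit ball is at most $c$. In the second region the surface consists of a compact piece of a catenoid and two distant, nearly flat caps. A unit ball meets at most one of these three pieces. The complete catenoid has $\int|A|^2d\mu=8\pi$, and a compact piece has strictly less. This proves the concentration bound.

Suppose now that $T>\tau$ along a sequence $\kappa\to0$. By \eqref{EQinit},
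\[
\kappa^{-1}I_\phi(0)\to\int_0^\infty\phi\,v\,r\,dr\,.
\]
By Proposition \ref{PRneck}, $r(s)\to s$ locally uniformly in $s$ and uniformly in $t$. So \eqref{EQIdot} and the bound on $\int\delta^2dt$ give
\[
\kappa^{-1}|I_\phi(t)-I_\phi(t')|\le c\,|t-t'|^{1/2}\big(\vn\phi_{L^2(r\,dr)}+o(1)\big)\,,
\]
where $c$ is independent of $\phi$. Apply the Arzel\`a--Ascoli theorem to a countable $L^2$-dense family of test functions, and then the Riesz representation theorem. We obtain a subsequence and a radial function $u\in C([0,\tau];L^2(\R^2))$ with $u(\cdot,0)=v$, such that
\[
\kappa^{-1}I_\phi(t)\to\int_0^\infty\phi\,u(\cdot,t)\,r\,dr
\]
uniformly in $t$, for every radial $\phi\in C_c^\infty(\R^2)$.

Integrate Proposition \ref{PRlinear} in time, divide by $\kappa$, and use $\int_0^\tau\delta\,dt\le c\kappa$. In the limit, $\partial_tu+\Delta^2u=0$ in the sense of distributions on all of $\R^2$, including the origin. Radial test functions suffice here because $u$ is radial. Taking Fourier transforms gives $u(\cdot,\tau)=e^{-\tau\Delta^2}v$. This function is smooth, and $u(0,\tau)<0$ by Lemma \ref{LMv}.

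On the other hand, \eqref{EQneck2} gives $z\ge-c\kappa s$. It also shows that $\cos\theta\to1$ locally uniformly in $s>0$. Testing with $\phi\ge0$ supported away from the origin, we obtain $u(x,\tau)\ge-c|x|$ for $x\ne0$. Hence $u(0,\tau)\ge0$. This contradiction shows that $T\le\tau$ for all small $\kappa$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BHK} J. B. van den Berg, J. Hulshof and J. R. King, \emph{Formal asymptotics of bubbling in the harmonic map heat flow}, SIAM J. Appl. Math. \textbf{63} (2003), 1682--1717.

\bibitem{Bernard} Y. Bernard, \emph{Noether's theorem and the Willmore functional}, Adv. Calc. Var. \textbf{9} (2016), 217--234.

\bibitem{Blatt} S. Blatt, \emph{A singular example for the Willmore flow}, Analysis \textbf{29} (2009), 407--430.

\bibitem{BS} S. Blatt and M. Schlierf, \emph{A new localization approach for Willmore flows: Asymptotic analysis for the Dirichlet problem}, arXiv:2610.26602.

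\bibitem{Bryant} R. L. Bryant, \emph{A duality theorem for Willmore surfaces}, J. Differential Geom. \textbf{20} (1984), 23--53.

\bibitem{Hartman} P. Hartman, \emph{Geodesic parallel coordinates in the large}, Amer. J. Math. \textbf{86} (1964), 705--727.

\bibitem{JK} J. Jost and H. Karcher, \emph{Geometrische Methoden zur Gewinnung von a-priori-Schranken f\"ur harmonische Abbildungen}, Manuscripta Math. \textbf{40} (1982), 27--77.

\bibitem{KS01} E. Kuwert and R. Sch\"atzle, \emph{The Willmore flow with small initial energy}, J. Differential Geom. \textbf{57} (2001), 409--441.

\bibitem{KS02} E. Kuwert and R. Sch\"atzle, \emph{Gradient flow for the Willmore functional}, Comm. Anal. Geom. \textbf{10} (2002), 307--339.

\bibitem{KS04} E. Kuwert and R. Sch\"atzle, \emph{Removability of point singularities of Willmore surfaces}, Ann. of Math. \textbf{160} (2004), 315--357.

\bibitem{LN} T. Lamm and H. T. Nguyen, \emph{Branched Willmore spheres}, J. Reine Angew. Math. \textbf{701} (2015), 169--194; arXiv:1112.2877.

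\bibitem{Langer} J. Langer, \emph{A compactness theorem for surfaces with $L_p$-bounded second fundamental form}, Math. Ann. \textbf{270} (1985), 223--234.

\bibitem{Li} L.-S. Li, \emph{Willmore flow of complete surfaces}, arXiv:2212.08692.

\bibitem{Link} F. Link, \emph{Gradient flow for the Willmore functional in Riemannian manifolds of bounded geometry}, Dissertation, Universit\"at Freiburg, 2013; arXiv:1308.6055.

\bibitem{MS} U. F. Mayer and G. Simonett, \emph{A numerical scheme for axisymmetric solutions of curvature-driven free boundary problems, with applications to the Willmore flow}, Interfaces Free Bound. \textbf{4} (2002), 89--109.

\bibitem{MWW} J. Metzger, G. Wheeler and V.-M. Wheeler, \emph{Willmore flow of surfaces in Riemannian spaces I: Concentration-compactness}, arXiv:1308.6024.

\bibitem{MuS} S. M\"uller and V. \v Sver\'ak, \emph{On surfaces of finite total curvature}, J. Differential Geom. \textbf{42} (1995), 229--258.

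\bibitem{Riviere} T. Rivi\`ere, \emph{Analysis aspects of Willmore surfaces}, Invent. Math. \textbf{174} (2008), 1--45.

\bibitem{SST} K. Shiohama, T. Shioya and M. Tanaka, \emph{The geometry of total curvature on complete open surfaces}, Cambridge Tracts in Mathematics 159, Cambridge University Press, 2003.

\bibitem{Simon} L. Simon, \emph{Existence of surfaces minimizing the Willmore functional}, Comm. Anal. Geom. \textbf{1} (1993), 281--326.

\bibitem{SZ} J. Sun and J. Zhou, \emph{A Gromov-Hausdorff convergence theorem of surfaces in $\R^n$ with small total curvature}, arXiv:1904.02590.

\end{thebibliography}

\end{document}
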